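# A sharp quantum energy inequality for general two-dimensional quantum field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fewster and Verch asked whether quantum energy inequalities can be obtained in a general axiomatic setting. We answer this in two-dimensional Minkowski space, for spatial, null and spacetime averages. Under standard axioms, every theory whose stress tensor has canonical short-distance scaling obeys

$$\int g(x)^2\,\langle T_{00}(t,x)\rangle\,dx\ \ge\ -\frac{c+\bar c}{12\pi}\int g'(x)^2\,dx ,$$

where $c,\bar c$ are the ultraviolet central charges. No conformal symmetry, integrability, field equation or weak coupling is assumed. The constant is optimal, and the scaling hypothesis is necessary for any bound of this form. The inequality is a case of a dominant energy inequality on spacelike and null curves. We also prove it directly for all $P(\phi)_2$ models at every coupling.

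## 1. Introduction

A quantum energy inequality (QEI) is a lower bound on an averaged energy density. After proving a state-independent QEI for the free Dirac field, Fewster and Verch [1] suggested that such bounds are a general feature of quantum field theory, and asked for an axiomatic derivation. The best previous results in this direction are the following; see [2] for a recent review.

* **Conformal theories.** Flanagan [3] found the sharp QEI for the two-dimensional massless scalar field. Fewster and Hollands [4] extended it to two-dimensional conformal field theories.
* **Particular interacting models.** QEIs hold for the massive Ising model [5] and for models with constant scattering matrix. For other integrable models they are known at one-particle level [6]. Fröb and Cadamuro [7] proved a worldline QEI for the sine-Gordon model with $\beta^2<4\pi$, with an adiabatic cutoff and in a class of quasifree states.
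* **Axiomatic results.** Verch [8] proved the averaged null energy condition in two dimensions, which concerns complete null lines. The local bounds of [9, 10] depend on the state. So do the quantum null energy condition (QNEC) [11] and the quantum dominant energy condition [12, 13], which bound energy by derivatives of entropy.
* **Conditional null bounds.** Fliss and Rolph [14] deduced the Fewster–Hollands bound on null lines from a strengthened QNEC which, as they note, is not proved in general. They obtained further null bounds by assuming that null intervals are governed by the ultraviolet fixed point.

To our knowledge, no state-independent local lower bound on the energy density has previously been derived from general axioms without conformal symmetry.

Our proof has two parts. First we show that the stress tensor on each null line generates a Virasoro algebra acting in the physical Hilbert space, even in a massive theory. This adapts the Lüscher–Mack argument [15]. It makes rigorous an instance of the physical idea that null surfaces see only the ultraviolet fixed point [14, 16].

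Null-line bounds do not control the trace of the stress tensor, which contains the potential energy. In the second part we approximate a spacelike curve by a staircase of null segments. Starting from the positivity of the total null momentum, we apply one diffeomorphism on each step. Locality prevents the steps from interfering, and we never need to know how the trace transforms.

## 2. Setting and results

Put $u=t-x$ and $v=t+x$, so that two points are spacelike separated when $\Delta u\,\Delta v<0$. Translations act by $e^{i(uP+v\bar P)}$. The Hamiltonian is $H=P+\bar P$, and $\mathcal D=\bigcap_n D(H^n)$. We write $\langle X\rangle_\psi=\langle\psi,X\psi\rangle$. Our axioms are of the kind used in [8, 10].

**(A1) Vacuum sector.** There is a local, isotonous, Poincaré covariant net of von Neumann algebras $\mathcal A(O)$ on a Hilbert space $\mathcal H$, indexed by double cones. We have $P,\bar P\ge0$. The vacuum $\Omega$ is Poincaré invariant, spans the translation-invariant vectors, and is cyclic for each $\mathcal A(O)$.

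Let $\mathcal A_\infty(O)$ consist of the elements of $\mathcal A(O)$ that are norm-smooth under translations. They preserve $\mathcal D$.

**(A2) Stress tensor.** There is a hermitian, symmetric, conserved, covariant field $T_{\mu\nu}$ with zero vacuum expectation. For some $\ell$, the form $(1+H)^{-\ell}T_{\mu\nu}(0)(1+H)^{-\ell}$ is bounded. The closure of $T_{\mu\nu}(F)$ is affiliated with $\mathcal A(O)$ when $\operatorname{supp}F\subset O$.

The energy bound makes $T_{\mu\nu}$ a tempered field on the invariant domain $\mathcal D$, with smooth matrix elements [17].

**(A3) Generation of translations.** Let $X$ be an element of some $\mathcal A_\infty(O)$, or a compactly smeared component of the stress tensor. Then, for $\psi\in\mathcal D$,

$$\int\langle\psi,[T_{0\mu}(0,x),X]\Omega\rangle\,dx=\langle\psi,P_\mu X\Omega\rangle .$$

Write $T=T_{uu}$, $\Theta=T_{uv}$ and $\bar T=T_{vv}$. We regard these as functions of $(u,v)$ and smear them with $du\,dv$. Then $T_{00}=T+2\Theta+\bar T$. Conservation says that

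$$j=T\,du-\Theta\,dv,\qquad \bar j=\bar T\,dv-\Theta\,du$$

are closed one-forms. They are the currents of $P$ and $\bar P$. Every statement about $T$ has a mirror image about $\bar T$.

**Central charges.** Let $\mu$ and $\mu_\Theta$ be the spectral measures of the two-point functions of $T$ and $\Theta$, on the joint spectrum $(p,q)$ of $(P,\bar P)$. Under the boost $(p,q)\mapsto(\lambda p,q/\lambda)$, the measure $\mu$ scales by $\lambda^4$ and $\mu_\Theta$ is invariant. Both are locally finite and have no mass at the origin. Hence $\mu$ gives no mass to $\{p=0\}$, and $\mu_\Theta$ gives no mass to $\{pq=0\}$. Using conservation as well, and putting $s=pq$, we obtain

$$d\mu=\frac1{48\pi^2}\,p^3\,dp\,d\rho(s),\qquad d\mu_\Theta=(q/p)^2\,d\mu \tag{1}$$

for a polynomially bounded positive measure $\rho$ on $[0,\infty)$. Define

$$c=\rho([0,\infty)),$$

and define $\bar\rho$ and $\bar c$ in the same way from $\bar T$. This is the usual spectral definition of the ultraviolet central charge [18]. A free scalar of any mass has $c=\bar c=1$.

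Our scaling hypothesis says that the stress tensor is no more singular at short distances than a field of dimension two. Put $F_\lambda=F(\cdot/\lambda)$.

**(S) Canonical scaling.** For all $n$ and all $F_1,\dots,F_n\in\mathcal S(\mathbb R^2)$,

$$\sup_{0<\lambda\le1}\big|\langle T(F_{1,\lambda})\cdots T(F_{n,\lambda})\rangle_\Omega\big|<\infty,$$

and the same holds for $\bar T$.

We do not assume that a scaling limit exists.

**Theorem 1 (dominant energy inequality).** *Assume (A1)–(A3) and (S). Then $c<\infty$. For every nonincreasing $C^1$ function $\sigma$, every real $g\in C_c^\infty(\mathbb R)$ and every unit vector $\psi\in\mathcal D$,*

$$\int g(u)^2\,\big\langle T(u,\sigma(u))-\sigma'(u)\,\Theta(u,\sigma(u))\big\rangle_\psi\,du\ \ge\ -\frac c{12\pi}\int g'(u)^2\,du. \tag{2}$$

*If $\sigma$ is constant, then for each $g$ the right side is the infimum of the left side over $\psi$.*

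The left side of (2) is the weighted flux of $j$ through the achronal curve $v=\sigma(u)$. Classically, the dominant energy condition says that all such fluxes of $j$ and $\bar j$ are nonnegative.

**Theorem 2 (characterization).** *Assume (A1)–(A3). Then (S) holds if and only if there is $K<\infty$ such that*

$$\int g(x)^2\,\langle T_{00}(0,x)\rangle_\psi\,dx\ \ge\ -K\int g'(x)^2\,dx \tag{3}$$

*for all real $g\in C_c^\infty(\mathbb R)$ and all unit vectors $\psi\in\mathcal D$. In that case the least such constant is*

$$K=\frac{c+\bar c}{12\pi}.$$

*Moreover, for real $F\in\mathcal S(\mathbb R^2)$, each $T_{\mu\nu}(F)$ is then essentially self-adjoint on $\mathcal D$ and satisfies $\|T_{\mu\nu}(F)\psi\|\le C_F\|(1+H)\psi\|$.*

Integrating (3) over time gives a spacetime QEI. For real $G\in C_c^\infty(\mathbb R^2)$,

$$\int G^2\,\langle T_{00}\rangle_\psi\,dt\,dx\ \ge\ -\frac{c+\bar c}{12\pi}\int(\partial_xG)^2\,dt\,dx .$$

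We do not verify the axioms on the stress tensor in constructive models. Instead we prove (3) directly for the basic interacting family.

Let $\phi,\pi$ be the time-zero fields on the Fock space of mass $m>0$, with free Hamiltonian $H_0$. For a real polynomial $V$ that is bounded below, let

$$e(V)=\lim_{l\to\infty}\frac1l\inf\operatorname{spec}\Big(H_0+\int_0^l{:}V(\phi(x)){:}\,dx\Big)$$

be the vacuum energy density. This limit exists [19].

**Theorem 3 ($P(\phi)_2$).** *For every such $V$, every real $g\in C_c^\infty(\mathbb R)$, and every finite-particle unit vector $\psi$ with Schwartz wave functions,*

$$\int g^2\,\Big\langle{:}\tfrac12(\pi^2+\phi'^2+m^2\phi^2)+V(\phi){:}-e(V)\Big\rangle_\psi\,dx\ \ge\ -\frac1{6\pi}\int g'^2\,dx .$$

Thus Flanagan's spatial bound for the free massless field holds unchanged for every mass and every polynomial interaction.

## 3. Two elementary tools

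**Lemma 4.** *For each $O$ and $n$, the space $\mathcal A_\infty(O)\Omega$ is a core for $(1+H)^n$.*

*Proof.* Suppose $\chi\perp(1+H)^n\mathcal A_\infty(O)\Omega$. Choose $O_1$ with closure inside $O$, and let $\psi\in\mathcal A_\infty(O_1)\Omega$. The function $\langle\chi,(1+H)^ne^{itH}\psi\rangle$ vanishes for small $t$. Since $H\ge0$, it vanishes for all $t$, and so $\chi\perp\psi$. Such $\psi$ are dense, so $\chi=0$. ∎

Call a family of forms $Z$ on $\mathcal D$ *uniformly $H$-bounded* if the forms $(1+H)^{-n}Z(1+H)^{-n}$ are uniformly bounded for some $n$. By Lemma 4, inequalities and convergence statements for such forms need only be checked on $\mathcal A_\infty(O)\Omega$, for one $O$ of our choice.

The second tool is locality. If $Z$ is an integral of the stress tensor over a compact set spacelike to $O$, then

$$\langle A\Omega,ZA'\Omega\rangle=\langle A'^*A\Omega,Z\Omega\rangle\qquad(A,A'\in\mathcal A_\infty(O)). \tag{4}$$

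Sections 4–6 assume (A1)–(A3) and (S).

## 4. The inequality on a null line

For $h\in C_c^\infty(\mathbb R)$, define the form $T_v(h)=\int h(u)T(u,v)\,du$ on $\mathcal D$.

**Proposition 5.** *We have $c<\infty$. For real $g\in C_c^\infty(\mathbb R)$,*

$$T_v(g^2)\ge-\frac c{12\pi}\int g'^2\quad\text{on }\mathcal D.$$

By translation we may take $v=0$. The proof has four steps.

### Step 1. A limit field

For $F\in\mathcal S(\mathbb R^2)$ put

$$F^\varepsilon(u,v)=\varepsilon^{-1}F(u,v/\varepsilon),\qquad f(u)=\int F(u,v)\,dv.$$

The boost $(u,v)\mapsto(u/\lambda,\lambda v)$ carries $T(F_\lambda)$ to $T(F^{\lambda^2})$. So (S) says that the vectors $T(F_1^\varepsilon)\cdots T(F_n^\varepsilon)\Omega$ are bounded for $0<\varepsilon\le1$.

With $\hat F(p,q)=\int e^{i(pu+qv)}F$, we have $\widehat{F^\varepsilon}(p,q)=\hat F(p,\varepsilon q)$. Fatou's lemma and (1) give $c<\infty$. Dominated convergence then gives the norm limits

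$$T(F^\varepsilon)\Omega\to T_0(f)\Omega,\qquad \varepsilon\,\Theta(F^\varepsilon)\Omega\to0. \tag{5}$$

Here $T_v(f)\Omega$ is a vector in $\mathcal H$, with

$$\|T_v(f)\Omega\|^2=\frac c{48\pi^2}\int_0^\infty p^3|\hat f(p)|^2dp\ \le\ C\|f'\|_2\|f''\|_2 . \tag{6}$$

Fix an ultrafilter on $(0,1]$ converging to $0$. Let $\tilde{\mathcal H}$ be the corresponding ultrapower of $\mathcal H$. Its vectors are bounded families $(\xi_\varepsilon)$ modulo null families, with inner product $\lim\langle\xi_\varepsilon,\eta_\varepsilon\rangle$. It contains $\mathcal H$ as the constant families, and bounded operators on $\mathcal H$ act on it.

Define

$$\tilde T(F_1)\cdots\tilde T(F_n)\Omega=\big(T(F_1^\varepsilon)\cdots T(F_n^\varepsilon)\Omega\big)_\varepsilon ,$$

and let $\mathcal K\subset\tilde{\mathcal H}$ be the closed span of these vectors. They are tempered distributions by the Banach–Steinhaus theorem. Rescaling $v$ preserves spacelike separation and the spectrum condition, commutes with boosts, and maps translations to translations. So $\tilde T$ is a Wightman field on $\mathcal K$, except that uniqueness of its vacuum is not yet known.

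The Reeh–Schlieder theorem does not need that uniqueness. Hence a local polynomial in $\tilde T$ that annihilates $\Omega$ is zero [20, §4-2].

By (5), $\tilde T(\partial_vG)\Omega=0$ for all test functions $G$. Therefore $\partial_v\tilde T=0$, and $\tilde T(F)=L(f)$ for a field $L$ on the line, with $L(f)\Omega=T_0(f)\Omega$. Disjoint $u$-intervals can be placed at spacelike separation, so $[L(u),L(u')]=0$ for $u\ne u'$. Boosts act by $L(u)\mapsto\lambda^2L(\lambda u)$.

### Step 2. The vectors $L(f)L(g)\Omega$ lie in $\mathcal H$

Take real $F,G\in C_c^\infty$ supported in the opposite wedges $\{u<0<v\}$ and $\{v<0<u\}$. Then $X_\varepsilon=T(F^\varepsilon)$ commutes with $Y_\delta=T(G^\delta)$ for all $\varepsilon,\delta$. We have

$$\|X_\varepsilon(Y_\varepsilon-Y_\delta)\Omega\|^2\le\|(Y_\varepsilon-Y_\delta)\Omega\|\;\|X_\varepsilon^2(Y_\varepsilon-Y_\delta)\Omega\| .$$

The first factor tends to zero as $\varepsilon,\delta\to0$, by (5). The second is bounded, because $\|X_\varepsilon^2Y_\delta\Omega\|^2=\langle X_\varepsilon^4\Omega,Y_\delta^2\Omega\rangle$. The same estimate applies to $Y_\delta(X_\varepsilon-X_\delta)\Omega$. So $X_\varepsilon Y_\varepsilon\Omega$ converges in $\mathcal H$.

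Consequently, for $\xi\in\tilde{\mathcal H}$ orthogonal to $\mathcal H$, the distribution $\langle\xi,\tilde T(x)\tilde T(y)\Omega\rangle$ vanishes on an open set. By the spectrum condition it is the boundary value of a function holomorphic in a tube. It therefore vanishes identically.

### Step 3. The Virasoro relation

The $\mathcal H$-valued distribution $C(f,g)=[L(f),L(g)]\Omega$ has finite order and is supported on the diagonal. So it has a unique finite expansion

$$C(f,g)=\sum_k O_k(f^{(k)}g)$$

with translation-covariant $\mathcal H$-valued distributions $O_k$. A boost sends $O_k(h)$ to $\lambda^{2-k}O_k(h(\cdot/\lambda))$.

Write $\|O_k(h)\|^2=\int|\hat h|^2d\nu_k$. Then

$$\int|\hat h(\lambda p)|^2d\nu_k(p)=\lambda^{2k-6}\int|\hat h|^2d\nu_k .$$

As $\lambda\to\infty$, the left side tends to $|\hat h(0)|^2\nu_k(\{0\})$. It follows that:

* $O_k=0$ for $k>3$;
* $\nu_k$ has no atom at $0$ for $k<3$;
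* $O_3(h)=\xi\int h$ for a boost-invariant vector $\xi\in\mathcal H$.

The spectral measures of $P$ and $\bar P$ in $\xi$ are finite and dilation invariant, so they are concentrated at $0$. By (A1), $\xi$ is a multiple of $\Omega$.

Next insert $f=e^{i\omega u}a$ and $g=e^{-i\omega u}b$ into $C(f,g)+C(g,f)=0$. The $O_3$ terms cancel, and the coefficient of $\omega^2$ is $-2O_2(ab)$. Thus $O_2=0$.

To find $O_0$ we use (A3). Let $G$ be real and supported in $(-a,a)^2$, with $\int G\,dv=g$. Let $f\in C_c^\infty$ be real and equal to $1$ on $[-a-1,a+1]$. Put $F(u,v)=f(u)\theta(u+v)$, where $\theta\in C_c^\infty(-1,1)$ is real and has integral $1$. Then

$$T(F^\varepsilon)+\varepsilon\Theta(F^\varepsilon)=\int ds\,\theta(s)\int_{v=\varepsilon(s-u)}f\,j .$$

On these lines, the points where $f\ne1$ are spacelike to $\operatorname{supp}G^\varepsilon$. Since $j$ is closed, (A3) gives

$$[T(F^\varepsilon)+\varepsilon\Theta(F^\varepsilon),\,T(G^\varepsilon)]\Omega=P\,T(G^\varepsilon)\Omega=i\,T((\partial_uG)^\varepsilon)\Omega .$$

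Pair this with $A\Omega$, where $A\in\mathcal A_\infty(O)$ and $O$ is spacelike to all the supports. The contribution of $\Theta$ is at most $2\|A\|\,\|\varepsilon\Theta(F^\varepsilon)\Omega\|\,\|T(G^\varepsilon)\Omega\|$, which tends to zero by (5). Hence

$$O_0(g)=C(f,g)=iL(g')\Omega.$$

For the same pair, $C(g,f)=-C(f,g)$ gives $O_1(g')=-2iL(g')\Omega$. There is no atom at zero momentum, so $O_1(h)=-2iL(h)\Omega$ for all $h$. The multiple of $\Omega$ in $O_3$ is fixed by the two-point function (6). By the Reeh–Schlieder theorem we obtain the operator identity

$$[L(f),L(g)]=iL(fg'-f'g)+\frac{ic}{24\pi}\int f'''g . \tag{7}$$

Relation (7) and the spectrum condition determine all Wightman functions of $L$, by commuting annihilating parts to the right. So $L$ is the stress tensor of the unitary vacuum representation of the Virasoro algebra with central charge $c$ [15]. We use two known facts about this representation.

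* For real $f\in C_c^\infty$, $L(f)$ is essentially self-adjoint on any core for the conformal Hamiltonian [21]. The Wightman domain is such a core, by the argument of Lemma 4.
* For real $g\in C_c^\infty$, $L(g^2)+\frac c{12\pi}\int g'^2\ge0$ [4].

### Step 4. Transfer to the physical Hilbert space

Choose a real $F\in C_c^\infty$ with $\int F\,dv=g^2$. Let $A\in\mathcal A_\infty(O)$, with $O$ spacelike to the supports of all $F^\varepsilon$. Let $B\ge0$ be the compression of $A^*A$ to $\mathcal K$.

Since $A^*A$ commutes with every $T(F^\varepsilon)$, we have

$$\langle L(g^2)\xi,B\eta\rangle=\langle\xi,BL(g^2)\eta\rangle$$

on the Wightman domain of $L$. By essential self-adjointness, $B$ commutes with the closure of $L(g^2)$. Using (4) and (5),

$$\Big\langle T_0(g^2)+\frac c{12\pi}\int g'^2\Big\rangle_{A\Omega}=\Big\langle\Omega,\,B\Big(L(g^2)+\frac c{12\pi}\int g'^2\Big)\Omega\Big\rangle\ \ge\ 0 .$$

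Lemma 4 extends this to $\mathcal D$. This proves Proposition 5. ∎

## 5. Null-line operators on the whole Hilbert space

Let $\zeta\in C_c^\infty(\mathbb R)$ take values in $[0,1]$ and equal $1$ near $0$. Put $\zeta_R=\zeta(\cdot/R)$.

**Lemma 6.** *As $R\to\infty$:*

*(a) For $k\in C_c^\infty(\mathbb R\setminus\{0\})$, the matrix elements on $\mathcal D$ of $M_R=R^{-1}\int k(u/R)\,\Theta(u,v)\,du$ tend to zero. They are bounded uniformly in $R$ and $v$.*

*(b) For any $O$ and any $A\in\mathcal A_\infty(O)$, we have $\langle T_v(\zeta_R)\rangle_{A\Omega}\to\langle P\rangle_{A\Omega}$.*

*Proof.* (a) The forms $M_R$ are uniformly $H$-bounded. We may assume that $k$ is supported on one side of $0$. Then a single double cone is spacelike to all the supports. By Lemma 4 and (4), it suffices to show that

$$(1+H)^{-\ell}M_R\Omega=\hat k(RP)\,(1+H)^{-\ell}\Theta(0,v)\Omega\ \to\ 0.$$

This holds because $\mu_\Theta$ gives no mass to $\{p=0\}$.

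(b) Let $O\subset(-a,a)^2$. The smooth closed form $\langle A\Omega,[j,A]\Omega\rangle$ equals $d\varphi$ for a function $\varphi$. By locality and (A3), we can take $\varphi=0$ on $\{u<-a,\ v>a\}$ and $\varphi=\langle P\rangle_{A\Omega}$ on $\{u>a,\ v<-a\}$. Then

$$\langle T_v(\zeta_R)\rangle_{A\Omega}=\langle A^*A\Omega,T_v(\zeta_R)\Omega\rangle-\int\zeta_R'(u)\,\varphi(u,v)\,du .$$

The first term tends to zero by (6). In the second, replace $v$ by $-2a$ where $u>0$, and by $2a$ where $u<0$. The error is an integral over $v$ of matrix elements covered by (a), so it tends to zero. For large $R$, what remains is $\langle P\rangle_{A\Omega}$. ∎

Let $\mathcal E$ be the space of real smooth functions $h$ with $h'\in C_c^\infty$. Put $\|h\|_*=\|h\|_\infty+\|h'\|_2$ and $N=P+1$.

**Lemma 7.** *For $h\in\mathcal E$, the limit $T_v(h)=\lim_{R\to\infty}T_v(h\zeta_R)$ exists as a form on $D(N^{1/2})$. It satisfies*

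$$\pm T_v(h)\le C\|h\|_*N,\qquad T_v(1)=P. \tag{8}$$

*If $\operatorname{supp}h\subset(0,\infty)$, then $T_v(h(\cdot/R))\to0$. For each $\psi\in\mathcal D$ there is a smooth function $\Pi$ with $d\Pi=\langle j\rangle_\psi$ and*

$$\langle T_v(h)\rangle_\psi=h(+\infty)\langle P\rangle_\psi-\int h'(u)\,\Pi(u,v)\,du\qquad(h\in\mathcal E). \tag{9}$$

*Proof.* First let $h$ have compact support, and let $M>2\|h\|_\infty$. Apply Proposition 5 to $g=\zeta_R\sqrt{M\mp h}$. Let $R\to\infty$, using Lemma 6(b) with $\zeta^2$ in place of $\zeta$. This gives

$$\pm T_v(h)\le MP+\frac c{24\pi M}\|h'\|_2^2$$

on local vectors, and hence on $\mathcal D$. Taking $M=3\|h\|_*$ gives the bound in (8). The form therefore extends to $D(N^{1/2})$.

For $h\in\mathcal E$ we have $\|h\zeta_R\|_*\to\|h\|_*$. So convergence need only be checked on one space $\mathcal A_\infty(O)\Omega$. For constant $h$ this is Lemma 6(b). If $h$ is supported on a half-line, choose $O$ spacelike to that half of the null line. By (6), the vectors $T_v(h\zeta_R)\Omega$ are Cauchy, and (4) gives convergence. These two cases span $\mathcal E$.

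If $\operatorname{supp}h\subset(0,\infty)$, the same argument gives $T_v(h(\cdot/R))\to0$, since the right side of (6) is then $O(R^{-2})$.

Finally, choose any $\Pi$ with $d\Pi=\langle j\rangle_\psi$. The difference between the two sides of (9) is linear in $h$. It vanishes for constant $h$ and for compactly supported $h$, so it equals $\kappa(v)\int h'$ for some function $\kappa$. Conservation and Lemma 6(a) give

$$\langle T_v(h)-T_{v'}(h)\rangle_\psi=\int_{v'}^vdy\int h'(u)\,\langle\Theta(u,y)\rangle_\psi\,du .$$

Since $\partial_v\Pi=-\langle\Theta\rangle_\psi$, the function $\kappa$ is constant. We absorb it into $\Pi$. ∎

For symmetric operators $X,Y$ on $D(P)$, write $\langle[X,Y]\rangle_\psi=\langle X\psi,Y\psi\rangle-\langle Y\psi,X\psi\rangle$.

**Lemma 8.** *Let $h,k\in C_c^\infty(\mathbb R)$ be real.*

*(a) $T_v(h)$ is an essentially self-adjoint operator on $D(P)$, and $\|T_v(h)\psi\|\le C_h\|N\psi\|$.*

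*(b) As forms on $D(P)$, we have $[P,T_v(h)]=iT_v(h')$, and relation (7) holds with $T_v$ in place of $L$.*

*(c) If $v'>v$ and $\max\operatorname{supp}k<\min\operatorname{supp}h$, then $[T_{v'}(k),T_v(h)]=0$ as a form on $D(P)$.*

*(d) For $\psi\in D(P)$, the vectors $\psi_s=e^{-isT_v(h)}\psi$ lie in $D(P)$, and $\|N\psi_s\|$ is locally bounded. For every symmetric operator $X$ on $D(P)$ with $XN^{-1}$ bounded,*

$$\frac d{ds}\langle X\rangle_{\psi_s}=i\,\langle[T_v(h),X]\rangle_{\psi_s}.$$

*Proof.* (a) Covariance gives $[P,T_v(h)]=iT_v(h')$ as forms. By (8), both $T_v(h)$ and its commutator with $N$ are form bounded by $N$. The claim is then Nelson's commutator theorem [22, Theorem X.36′].

(b) By (a) and covariance, $v\mapsto T_v(h)\psi$ is norm continuous for $\psi\in D(P)$. Take $F=h\otimes\theta$ and $G=k\otimes\theta$, with $\theta$ as in Step 3. For $\psi\in\mathcal D$ we then have $T(F^\varepsilon)\psi\to T_0(h)\psi$, and likewise for $G$. For $A$ smooth and localized spacelike to all the supports,

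$$\langle[T_0(h),T_0(k)]\rangle_{A\Omega}=\lim_\varepsilon\langle A^*A\Omega,[T(F^\varepsilon),T(G^\varepsilon)]\Omega\rangle=\langle A^*A\Omega,C(h,k)\rangle .$$

Now use (7), (4) and Lemma 4, and translate in $v$.

(c) Smear slightly in $v$ and $v'$, use locality, and remove the smearing as in (b).

(d) Put $R_\delta=(1+\delta N)^{-1}$ and $N_\delta=NR_\delta$. Then $[N_\delta,T_v(h)]=iR_\delta T_v(h')R_\delta$. Hence $\|[N_\delta,T_v(h)]\chi\|\le C_{h'}\|N_\delta\chi\|$. Gronwall's lemma gives $\|N_\delta\psi_s\|\le e^{C_{h'}|s|}\|N\psi\|$. Letting $\delta\to0$ proves the first assertion.

It follows that $X\psi_s$ is weakly continuous in $s$, while $\psi_s$ is norm differentiable. The derivative formula follows from

$$\langle X\rangle_{\psi_{s'}}-\langle X\rangle_{\psi_s}=\langle\psi_{s'}-\psi_s,X\psi_{s'}\rangle+\langle X\psi_s,\psi_{s'}-\psi_s\rangle .\qquad∎$$

## 6. The staircase argument

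For strictly positive $w\in\mathcal E$ define

$$Q(w)=\frac c{48\pi}\int\frac{w'^2}w\,du .$$

The next lemma allows us to reweight $P$ inside an operator inequality without changing terms localized at spacelike separation.

**Lemma 9.** *Fix $a$ and $v$. Let $Y$ be a real constant plus a finite sum of forms $T_{v_i}(h_i)$, where $v_i>v$ and $h_i\in\mathcal E$ vanishes on $[a,\infty)$.*

*(a) Suppose $w>0$, $w-1\in C_c^\infty(a,\infty)$ and $\int(1/w-1)=0$. Then there is a unitary $U_w$, mapping $D(P)$ onto itself, such that*

$$\langle T_v(w)+Q(w)\rangle_{U_w\psi}=\langle P\rangle_\psi,\qquad\langle Y\rangle_{U_w\psi}=\langle Y\rangle_\psi .$$

*(b) Suppose $w\in\mathcal E$ is strictly positive and equals $\alpha$ on a neighbourhood of $(-\infty,a]$. Then*

$$\alpha P+Y\ge0\quad\Longrightarrow\quad T_v(w)+Q(w)+Y\ge0 .$$

*Proof.* (a) Let $h\in C_c^\infty(a,\infty)$ be real, and let $\gamma_s$ be the flow of the vector field $h\,\partial_u$. Given $w_0>0$ with $w_0-1\in C_c^\infty$, put $w_s=(w_0\circ\gamma_s)/\gamma_s'$. Then

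$$\partial_sw_s=hw_s'-h'w_s=-w_s^2\,(h/w_s)'.$$

Integration by parts gives

$$\frac d{ds}Q(w_s)=\frac c{48\pi}\int(2w_sw_s''-w_s'^2)\Big(\frac h{w_s}\Big)'=\frac c{24\pi}\int h'''w_s .$$

By Lemma 8(b),

$$i[T_v(h),T_v(w_s)]=-T_v(\partial_sw_s)-\frac c{24\pi}\int h'''w_s .$$

So Lemma 8(d) shows that $\langle T_v(w_s)+Q(w_s)\rangle_{\psi_s}$ is constant in $s$.

By Lemma 8(c) and (d), each $\langle T_{v_i}(h_i\zeta_R)\rangle_{\psi_s}$ is constant as well. Letting $R\to\infty$ shows that $\langle Y\rangle_{\psi_s}$ is constant.

The group of compactly supported smooth diffeomorphisms of an open interval is simple [23]. The flows generate a nontrivial normal subgroup, so every element is a finite product of flows. The hypotheses on $w$ say that $w=1/\gamma'$ for such a diffeomorphism $\gamma$ of $(a,\infty)$. Start from $w_0=1$ and apply the preceding calculation to each factor of $\gamma$. The product of the resulting unitaries is $U_w$.

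(b) By homogeneity take $\alpha=1$, and put $r=w(+\infty)$. We modify $w$ far away so that (a) applies.

Choose a strictly positive $\eta\in\mathcal E$ with

$$\eta=r\ \text{ on }(-\infty,1],\qquad\eta(+\infty)=1,\qquad\int_0^\infty(1/\eta-1)=0.$$

Choose a real $\beta\in C_c^\infty(1,\infty)$ with integral $1$. The number

$$b=\int_{-\infty}^R(1/w-1)-R(1/r-1)$$

is independent of $R$ for large $R$. For such $R$ define

$$\frac1{\eta_R}=\frac1\eta-\frac{b\beta}R,\qquad w_R=w+\eta_R(\cdot/R)-r .$$

Then $w_R=w$ for $u\le R$ and $w_R=\eta_R(\cdot/R)$ for $u\ge R$. By construction, $w_R$ satisfies the hypotheses of (a). Hence

$$T_v(w_R)+Q(w_R)+Y\ge0.$$

Now $Q(w_R)=Q(w)+Q(\eta_R)/R\to Q(w)$. Also

$$T_v(w_R)-T_v(w)=T_v\big((\eta-r)(\cdot/R)\big)+T_v\big((\eta_R-\eta)(\cdot/R)\big),$$

and both terms tend to zero by Lemma 7. ∎

### Proof of Theorem 1

Fix $u_0<\dots<u_n$ and $v_0>\dots>v_{n-1}$. Let $w\in\mathcal E$ be strictly positive, with $w'$ supported in the union of the open intervals $I_i=(u_i,u_{i+1})$. Put

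$$h_i(u)=-\int_u^\infty w'\,1_{I_i},\qquad Y_k=\sum_{i<k}\Big(T_{v_i}(h_i)+\frac c{48\pi}\int_{I_i}\frac{w'^2}w\Big).$$

We claim that

$$w(u_k)P+Y_k\ge0\qquad(0\le k\le n). \tag{10}$$

For $k=0$ this is the spectrum condition. Assume it for some $k<n$. The function $w(u_{k+1})+h_k$ equals $w(u_k)$ to the left of $I_k$, equals $w$ on $I_k$, and is constant to the right of $I_k$. For $i<k$, we have $v_i>v_k$, and $h_i$ vanishes on $[u_k,\infty)$. So Lemma 9(b) applies with $a=u_k$ and $v=v_k$. Since

$$T_{v_k}\big(w(u_{k+1})+h_k\big)=w(u_{k+1})P+T_{v_k}(h_k),$$

it gives (10) for $k+1$.

Let $\sigma$ be the step function equal to $v_i$ on $I_i$. For a unit vector $\psi\in\mathcal D$, formula (9) turns the case $k=n$ of (10) into

$$w(+\infty)\langle P\rangle_\psi-\int w'(u)\,\Pi(u,\sigma(u))\,du\ \ge\ -Q(w). \tag{11}$$

Both sides are continuous under $L^2$ approximation of $w'$ on $[u_0,u_n]$, with $w(-\infty)$ fixed. So $w'$ need not vanish near the points $u_i$. The function $\Pi$ is continuous, and every continuous nonincreasing function on a compact interval is a uniform limit of strictly decreasing step functions. Hence (11) holds for every nonincreasing $C^1$ function $\sigma$ and every strictly positive $w\in\mathcal E$.

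Take $w=g^2+\delta$ and let $\delta\downarrow0$. Then

$$Q(g^2+\delta)=\frac c{12\pi}\int\frac{g^2g'^2}{g^2+\delta}\ \longrightarrow\ \frac c{12\pi}\int g'^2,$$

because $g'=0$ almost everywhere on $\{g=0\}$. Integrating by parts in (11), with $d\Pi=\langle j\rangle_\psi$, gives (2).

It remains to prove sharpness on a null line. Put $w=g^2+\delta\eta$, where $\eta>0$ and $\eta-1$ has compact support disjoint from $\operatorname{supp}g$. Choose $\eta$ so that $\int(\delta/w-1)=0$. By Lemma 9(a), the vector $\psi=U_{w/\delta}\Omega$ satisfies

$$\langle T_v(w)\rangle_\psi=-Q(w)=-Q(g^2+\delta)-\delta Q(\eta).$$

By Lemma 9(b), $T_v(\eta)\ge-Q(\eta)$. Therefore $\langle T_v(g^2)\rangle_\psi\le-Q(g^2+\delta)$. Approximate $\psi$ by vectors in $\mathcal D$ using (8), and let $\delta\downarrow0$. ∎

## 7. Proof of Theorem 2

If (S) holds, add (2) with $\sigma(u)=-u$ to its mirror image. Since $T_{00}=(T+\Theta)+(\bar T+\Theta)$, this gives (3) with $K=(c+\bar c)/12\pi$.

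Conversely, assume (A1)–(A3) and (3) with some constant $K$. Write $H[h]=\int h(x)T_{00}(0,x)\,dx$.

**The two-point function.** On the spectral region $p>0$, conservation gives $\Theta\Omega=-(q/p)T\Omega$ and $\bar T\Omega=(q/p)^2T\Omega$. So there $T_{00}\Omega=(1-q/p)^2T\Omega$. Use this on $\{p>q\}$ and its mirror image on $\{p<q\}$. With $k=|p-q|$ and $E=p+q=\sqrt{k^2+4s}$, formula (1) gives, for real $h$,

$$\|\Phi(H)H[h]\Omega\|^2=\frac1{48\pi^2}\int d(\rho+\bar\rho)(s)\int_0^\infty\frac{k^4}E\,|\Phi(E)|^2\,|\hat h(k)|^2\,dk . \tag{12}$$

Here $\Phi$ is any bounded function with sufficiently fast decay.

In particular, $\|(1+H)^{-n}H[\zeta_R^2]\Omega\|=O(1/R)$ for large $n$. Together with (A3), this shows that $\langle H[\zeta_R^2]\rangle_{A\Omega}\to\langle H\rangle_{A\Omega}$ for smooth local $A$. Insert $g=\zeta_R\sqrt{1+h}$ into (3) and let $R\to\infty$. By Lemma 4,

$$H+H[h]\ge-\frac K4\int\frac{h'^2}{1+h}\quad\text{on }\mathcal D\qquad(h\in C_c^\infty,\ h>-1). \tag{13}$$

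**The constant is optimal.** Apply (13) with $\delta h$ in place of $h$ to the vector $\Omega+\delta\chi$, where

$$\chi=-H^{-1}1_{[1/n,n]}(H)\,H[h]\Omega.$$

Compare the terms of order $\delta^2$, and then let $n\to\infty$. By (12),

$$\frac1{48\pi^2}\int d(\rho+\bar\rho)(s)\int_0^\infty\frac{k^4|\hat h|^2}{k^2+4s}\,dk\ \le\ \frac K4\int h'^2=\frac K{4\pi}\int_0^\infty k^2|\hat h|^2dk .$$

Replacing $h$ by $h(\cdot/\lambda)$ has the effect of replacing $s$ by $\lambda^2s$ in the denominator. As $\lambda\downarrow0$, monotone convergence gives $K\ge(c+\bar c)/12\pi$.

**Energy bounds and (S).** From (13),

$$\pm H[h]\le MH+\frac K{2M}\|h'\|_2^2\qquad(M>2\|h\|_\infty).$$

This extends to real Schwartz functions $h$ by continuity. Translating and integrating in time gives, for real $F\in\mathcal S(\mathbb R^2)$,

$$\pm T_{00}(F_\lambda)\le C_FN_\lambda,\qquad N_\lambda=1+\lambda H,$$

with $C_F$ independent of $\lambda$.

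The same holds in every Lorentz frame, since each boosted Hamiltonian is bounded by a multiple of $H$. Boosted energy densities have the form $a^2T+2\Theta+a^{-2}\bar T$, and three of them span all components. So the bound holds for every $T_{\mu\nu}(F_\lambda)$.

We also have $[N_\lambda,T_{\mu\nu}(F_\lambda)]=iT_{\mu\nu}((\partial_tF)_\lambda)$. At $\lambda=1$, Nelson's commutator theorem gives the essential self-adjointness and the linear bound stated in Theorem 2. For general $\lambda$, commuting powers of $N_\lambda$ to the right gives

$$\sup_\lambda\big\|N_\lambda^{k-1/2}\,T_{\mu\nu}(F_\lambda)\,N_\lambda^{-k-1/2}\big\|<\infty\qquad(k=0,1,2,\dots).$$

Since $N_\lambda\Omega=\Omega$, this implies (S). ∎

## 8. Proof of Theorem 3

This section is independent of the preceding ones. We combine Flanagan's change of coordinates [3] with two standard facts about $P(\phi)_2$. Wick ordering with respect to mass $M$ is written ${:}\ {:}_M$.

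**Fact 1 (scaling and mass shift [24]).** For a semibounded polynomial $W$ and $a\ge1$, define the polynomial $W^{[a]}$ by

$${:}W^{[a]}{:}_m=a^2\,{:}W{:}_{am}+\tfrac12(a^2-1)m^2\,{:}\phi^2{:}_m+\frac{m^2}{8\pi}\big(2a^2\log a-a^2+1\big).$$

Then $e(W^{[a]})=a^2e(W)$. The last two terms change the free mass from $m$ to $am$ and subtract the resulting vacuum energy.

**Fact 2 (linear lower bound [19]).** Suppose $W_y$ equals semibounded polynomials $W_i$ on finitely many adjacent intervals of lengths $l_i$, and vanishes elsewhere. Put $\mathcal W=\int{:}W_y(\phi(y)){:}\,dy$. Then

$$H_0+\mathcal W\ge\sum_il_i\,e(W_i)$$

on the common form domain of $H_0$ and $|\mathcal W|$.

We recall the argument. Put $H_t(W)=H_0+\int_0^t{:}W{:}$, and let $\Omega_0$ be the Fock vacuum. Nelson's symmetry gives

$$\langle\Omega_0,e^{-t(H_0+\mathcal W)}\Omega_0\rangle=\Big\langle\Omega_0,\prod_ie^{-l_iH_t(W_i)}\Omega_0\Big\rangle\le\prod_ie^{-l_i\inf\operatorname{spec}H_t(W_i)} .$$

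Apply $-t^{-1}\log$ and let $t\to\infty$. This bounds the spectrum. The statement on the form domain follows by truncating $\mathcal W$, since the truncated Hamiltonians converge in norm resolvent sense [22, §X.9].

**Change of coordinates.** Fix $\delta>0$ and put $w=1+g^2/\delta$. Define $y$ by $dy=dx/w$. The fields

$$\tilde\phi(y)=\phi(x(y)),\qquad\tilde\pi(y)=w\,\pi(x(y))$$

are canonical. We regard $\psi$ as a state of these fields, and compare it with their own Fock vacuum of mass $m$.

The vacuum two-point kernel of $\frac12(\pi\otimes\pi+\phi'\otimes\phi')$ has Fourier transform

$$\frac{|k|}2+\frac{(\omega_k-|k|)^2}{4\omega_k},\qquad\omega_k=\sqrt{k^2+m^2}.$$

So this kernel is the finite part of $-1/(2\pi(x-x')^2)$, plus a continuous function with diagonal value $m^2/8\pi$.

Let $D(y,y')$ be the expectation of

$$\tfrac12\big(\tilde\pi\otimes\tilde\pi+\tilde\phi'\otimes\tilde\phi'+m^2\tilde\phi\otimes\tilde\phi\big)$$

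in $\psi$, minus its expectation in the new vacuum. The singularities cancel, so $D$ is continuous. It decreases rapidly, because $x(y)$ is a translation near each end of the line and the vacuum kernels decay exponentially. With $\{x,y\}$ the Schwarzian derivative,

$$D(y,y)=w^2\big\langle{:}\tfrac12(\pi^2+\phi'^2){:}\big\rangle_\psi-\frac{\{x,y\}}{12\pi}+\frac{m^2}{8\pi}(w^2-1)+\frac{m^2}2\langle{:}\tilde\phi^2{:}_m\rangle_\psi . \tag{14}$$

Each vacuum-subtracted two-point function of $\tilde\phi$ and $\tilde\pi$ is integrable. So the positive kernel $n(k,k')=\langle\tilde a^*(k)\tilde a(k')\rangle_\psi$ of the new creation and annihilation operators is continuous. Fourier inversion gives

$$\int\omega_k\,n(k,k)\,dk=\int D(y,y)\,dy<\infty.$$

A regular state with finite expected particle number is a density matrix on Fock space [25, Theorem 5.2.14]. Thus $\psi$ defines a normal state in the new Fock representation, with $\langle\tilde H_0\rangle=\int D(y,y)\,dy$.

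The two vacuum covariances of $\tilde\phi$ differ by a continuous kernel with diagonal value $-(2\pi)^{-1}\log w$. Therefore the original Wick ordering at $x(y)$ is the ordering ${:}\ {:}_{wm}$ of $\tilde\phi(y)$.

This identification also holds for the integrated Wick polynomials as multiplication operators. Their mollified versions converge in every $L^p$, $p<\infty$, of both Gaussian measures. The law of the field in $\psi$ is absolutely continuous with respect to both, so the two limits agree almost surely. They are integrable for this law, since its density with respect to the original measure lies in $L^2$.

Now $\int\{x,y\}\,dy=-\frac12\int w'^2/w\,dx$. Combining this with (14), we obtain

$$\Big\langle H_0+\int(w-1)\,{:}\tfrac12(\pi^2+\phi'^2+m^2\phi^2)+V(\phi){:}\,dx\Big\rangle_\psi=\Big\langle\tilde H_0+\int{:}V_{w(x(y))}(\tilde\phi(y)){:}_m\,dy\Big\rangle-\frac1{24\pi}\int\frac{w'^2}w\,dx, \tag{15}$$

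where $V_a=\big((1-1/a)V\big)^{[a]}$.

**The lower bound.** The function $e$ is concave and $e(0)=0$. So Fact 1 gives

$$e(V_a)=a^2\,e\big((1-1/a)V\big)\ge a(a-1)\,e(V).$$

In the interaction term on the right of (15), approximate $w(x(y))$ uniformly by step functions that are at least $1$ and equal $1$ outside a fixed interval. Apply Fact 2 to each approximation. The expectations of the Wick powers are continuous in $y$, so we may pass to the limit. The first term on the right of (15) is then at least

$$e(V)\int w(w-1)\,dy=e(V)\int(w-1)\,dx .$$

Multiply (15) by $\delta$, and use $\delta(w-1)=g^2$ and $\delta\,w'^2/w\le4g'^2$. Letting $\delta\downarrow0$ proves Theorem 3. ∎

## 9. Scope of the result

**Timelike curves.** Fewster and Verch averaged along a timelike curve. No bound depending only on the central charges and the weight can hold there.

To see this, take the free scalar of mass $m$ and add $b(\partial_\mu\partial_\nu-\eta_{\mu\nu}\Box)\phi$ to its minimal stress tensor. Our hypotheses hold, with $c=\bar c=1+12\pi b^2$ for every $m$. Consider a coherent state whose Cauchy data are $\phi=-b\cosh mx$ and $\dot\phi=0$ on $[-R,R]$. It has

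$$\langle T_{00}(t,0)\rangle=-\tfrac12m^2b^2\qquad(|t|<R),$$

and both $m$ and $R$ are arbitrary. This agrees with the argument of Olum and Graham [26] that interactions can sustain static negative energy densities. Worldline bounds that depend on further details of the theory are not excluded.

**Higher dimensions.** Purely spatial QEIs fail in four dimensions even for a free field [27]. Whether spacetime-averaged, state-independent QEIs hold for general interacting theories in more than two dimensions remains open.

## References

1. C. J. Fewster, R. Verch, *A quantum weak energy inequality for Dirac fields in curved spacetime*, Commun. Math. Phys. 225 (2002) 331.
2. J. R. Fliss, *Modave lectures on energy conditions in quantum field theory and semi-classical gravity*, arXiv:2605.18964.
3. É. É. Flanagan, *Quantum inequalities in two dimensional Minkowski spacetime*, arXiv:gr-qc/9706006.
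4. C. J. Fewster, S. Hollands, *Quantum energy inequalities in two-dimensional conformal field theory*, arXiv:math-ph/0412028.
5. H. Bostelmann, D. Cadamuro, C. J. Fewster, *Quantum energy inequality for the massive Ising model*, arXiv:1304.7682.
6. H. Bostelmann, D. Cadamuro, J. Mandrysch, *Quantum energy inequalities in integrable models with several particle species and bound states*, arXiv:2302.00063.
7. M. B. Fröb, D. Cadamuro, *A quantum energy inequality in the Sine–Gordon model*, arXiv:2212.07377.
8. R. Verch, *The averaged null energy condition for general quantum field theories in two dimensions*, J. Math. Phys. 41 (2000) 206.
9. H. Bostelmann, C. J. Fewster, *Quantum inequalities from operator product expansions*, arXiv:0812.4760.
10. A. Much, A. G. Passegger, R. Verch, *An approximate local modular quantum energy inequality in general quantum field theory*, arXiv:2210.01145.
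11. F. Ceyhan, T. Faulkner, *Recovering the QNEC from the ANEC*, Commun. Math. Phys. 377 (2020) 999.
12. A. C. Wall, *Lower bound on the energy density in classical and quantum field theories*, Phys. Rev. Lett. 118 (2017) 151601.
13. S. Hollands, R. Longo, G. Morsella, *A quantum dominant energy condition*, arXiv:2608.01814.
14. J. R. Fliss, A. Rolph, *Curious QNEIs from QNEC: new bounds on null energy in quantum field theory*, arXiv:2510.26247.
15. M. Lüscher, G. Mack, unpublished manuscript (1976); see P. Furlan, G. M. Sotkov, I. T. Todorov, *Two-dimensional conformal quantum field theory*, Riv. Nuovo Cim. 12, no. 6 (1989) 1.
16. H. Casini, E. Testé, G. Torroba, *Modular Hamiltonians on the null plane and the Markov property of the vacuum state*, J. Phys. A 50 (2017) 364001.
17. K. Fredenhagen, J. Hertel, *Local algebras of observables and pointlike localized fields*, Commun. Math. Phys. 80 (1981) 555.
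18. A. Cappelli, D. Friedan, J. I. Latorre, *c-theorem and spectral representation*, Nucl. Phys. B 352 (1991) 616.
19. F. Guerra, L. Rosen, B. Simon, *Nelson's symmetry and the infinite volume behavior of the vacuum in $P(\phi)_2$*, Commun. Math. Phys. 27 (1972) 10; B. Simon, *The $P(\phi)_2$ Euclidean (Quantum) Field Theory*, Princeton, 1974.
20. R. F. Streater, A. S. Wightman, *PCT, Spin and Statistics, and All That*, Benjamin, 1964.
21. D. Buchholz, H. Schulz-Mirbach, *Haag duality in conformal quantum field theory*, Rev. Math. Phys. 2 (1990) 105.
22. M. Reed, B. Simon, *Methods of Modern Mathematical Physics II*, Academic Press, 1975.
23. W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974) 304.
24. F. Guerra, L. Rosen, B. Simon, *Boundary conditions for the $P(\phi)_2$ Euclidean field theory*, Ann. Inst. H. Poincaré A 25 (1976) 231.
25. O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer, 1997.
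26. K. D. Olum, N. Graham, *Static negative energies near a domain wall*, Phys. Lett. B 554 (2003) 175.
27. L. H. Ford, A. D. Helfer, T. A. Roman, *Spatially averaged quantum inequalities do not exist in four-dimensional spacetime*, Phys. Rev. D 66 (2002) 124012.
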